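\documentclass{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\mbar}{\overline{\M}}
\newcommand{\cbar}{\overline{\mathcal{C}}}
\newcommand{\so}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ram}{\mathrm{ram}}
\newcommand{\ip}{\frac{i}{2\pi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The Bogomolov--Miyaoka--Yau inequality in Nevanlinna theory]
{The Bogomolov--Miyaoka--Yau inequality \\ in Nevanlinna theory}
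\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bogomolov--Miyaoka--Yau inequality for transcendental families
of stable curves over finite covers of the complex plane, with the optimal
constant $3$ and with truncated counting functions.
This is the counterpart in Nevanlinna theory of Parshin's conjecture on
arithmetic surfaces.

As an application, a generically smooth family of genus $g \ge 5$ over $\cc$
is constant if all its non-separating nodes have thickness at least $3$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}
Let $\mbar_g$ be the moduli stack of stable curves of genus $g \ge 2$,
with Hodge class $\lambda$, boundary divisor $\delta$, and
$\kappa = 12\lambda - \delta$.
Let $p: B \to \cc$ be a finite holomorphic map from a connected Riemann
surface, and $\pi: X \to B$ a generically smooth holomorphic family of stable
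curves, with non-constant moduli map $f: B \to \mbar_g$.
A node $q$ of a fiber $X_b$ has a local equation $xy = s^{m_q}$, where $s$ is
a coordinate centered at $b$. We call $m_q$ its \emph{thickness}, and put
\[
 w(b) := \min \Big\{ 2g-2, \ \sum_{q \in \operatorname{Sing} X_b}
 \frac{3}{m_q} \Big\}.
\]
Write $T_\kappa$, $T_\delta$ for the characteristic functions of $f$,
$N_w$ for the counting function of the singular fibers weighted by $w$, and
$N_{\ram}$ for the counting function of the ramification of $p$.
Our goal is to prove the following inequality.

\begin{theorem} \label{t:main}
For $r$ outside a set of finite measure,
\[
 T_\kappa(r) \le N_w(r) + (2g-2) N_{\ram}(r) + O(\log T_\kappa(r)).
\]
In particular,
\begin{equation} \label{e:parshin}
 T_\kappa(r) \le 3\, T_\delta(r) + (2g-2) N_{\ram}(r) + O(\log T_\kappa(r)).
\end{equation}
\end{theorem}
\noindent
The constant $3$ cannot be lowered, even for $B = \cc$
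(Remark~\ref{r:sharp}).

\vspace{10pt}

For a family over a compact curve $B$, the inequality $c_1^2 \le 3c_2$ of
Miyaoka \cite{Mi1} and Yau \cite{Yau} reads
\begin{equation} \label{e:bmy}
 \deg f^*\kappa \le 3 \deg f^*\delta + (2g-2) \deg K_B .
\end{equation}
Parshin \cite{Pa} and Moret-Bailly \cite{MB} conjectured that an inequality
of this shape holds for arithmetic surfaces, with the logarithm of the
discriminant of the number field in place of $\deg K_B$, and showed that it
would make Mordell's conjecture effective.
The most direct transcription of \eqref{e:bmy} is false in genus two
\cite{BMM}.
Vojta's dictionary \cite{Vo1} replaces number fields by finite covers of
$\cc$, heights by characteristic functions, and the discriminant by
$N_{\ram}$. It turns Parshin's conjecture, with the geometric constants, into
\eqref{e:parshin}. To our knowledge this statement was open, even with $3$
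replaced by any constant independent of $g$.
We make no claim about number fields.

The earlier result closest to ours is the Arakelov--Nevanlinna inequality of
Brotbek and Brunebarbe \cite{BB} for variations of Hodge structure.
For a family of curves, it bounds $T_\lambda$ by the counting functions of the
singular fibers and of the ramification, times a constant which grows with
$g$. The same growth occurs in Vojta's canonical class inequality \cite{Vo2},
which K.~Liu \cite{Li} derived from the curvature of the Weil--Petersson
metric. In Theorem~\ref{t:main}, a fiber with one node has weight at most $3$
in every genus.

\vspace{10pt}

The classical proofs of \eqref{e:bmy} use the compactness of the surface.
Our strategy is to use only the compactness of the fibers.
Following Simpson \cite{Si}, we consider the Higgs bundle
$\Omega_X \oplus \so_X$, but we solve Hitchin's equation on one fiber at a
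time. When these restrictions are stable, the minimum of Donaldson's
functional \cite{Do} defines a metric on $B$ whose curvature dominates
$\kappa$. When they are not, we apply the same construction to the
destabilizing subbundle. This takes the place of Bogomolov's lemma on
invertible subsheaves of $\Omega_X$, as used in \cite{Mi1}.
The idea that stability on the fibers is enough for a Bogomolov inequality
comes from Moriwaki \cite{Mo1}.
Since our metric is defined by a minimum, it can be estimated with explicit
test functions, and the weight $3/m_q$ is the result of a calculation on an
annulus.

\vspace{10pt}

The construction is local on $B$, and works over any Riemann surface.
Over a compact one it recovers the following known refinement of
\eqref{e:bmy}, a case of Miyaoka's inequality \cite{Mi2}; see also
\cite{Vo2} and \cite{Ta}.

\begin{proposition}[See Remark~\ref{r:compact}] \label{p:compact}
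If $B$ is compact of positive genus, then
\[
 \deg f^*\kappa \le \sum_{b \in B} w(b) + (2g-2) \deg K_B .
\]
\end{proposition}

\vspace{10pt}

We give two applications. The first is an analogue of Nevanlinna's theorem on
totally ramified values, with a bound that does not grow with the genus.

\begin{corollary} \label{c:thick}
Let $g \ge 5$. A non-constant, generically smooth family of stable curves of
genus $g$ over $\cc$ has a non-separating node of thickness $1$ or $2$.
\end{corollary}

This is optimal, as all nodes of the family
$y^2 = (x-s)\prod_{j=1}^{2g} (x-j)$, $s \in \cc$, have thickness $2$.
The second application removes the singular fibers from the inequality.

\begin{corollary} \label{c:slope}
Let $D$ be an effective $\qq$-divisor on $\mbar_g$ of class
$c\lambda - \delta$, with $c < 3$. If $f(B)$ is not contained in the support
of $D$, then outside a set of finite measure
\[
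 \Big(1 - \frac{c}{3}\Big) T_\kappa(r)
 \le (2g-2) N_{\ram}(r) + O(\log T_\kappa(r)).
\]
\end{corollary}

By a theorem of Bakker and Grushevsky \cite{BG}, such divisors exist for all
large $g$.

\vspace{10pt}

Section~1 fixes the notation and states the results we quote.
In Section~2 we reduce Theorem~\ref{t:main} to a local statement, prove that
statement, and deduce the corollaries.
Appendix~A contains the lemma on the logarithmic derivative in the form we
need.


\section{Preliminaries}
We put $n := 2g-2$ and $dd^c := \ip \partial\dbar$, so that
$d\phi \wedge d^c\phi = \ip \partial\phi \wedge \dbar\phi$.
A Hermitian line bundle with a local holomorphic frame $e$ has Chern form
$-dd^c \log |e|^2$. The letter $C$ denotes a positive constant, which may
change from line to line.

\subsection{Metrics and charts on $\mbar_g$} \label{s:charts}
We view $\mbar_g$ and the universal curve $\pi: \cbar_g \to \mbar_g$ as
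compact complex orbifolds, and smoothness is meant in the orbifold sense.
The standard facts below can be found in \cite{ACG}.

A stable curve with $k \ge 0$ nodes has a versal deformation with coordinates
$t_1, \ldots, t_{3g-3}$ such that $\delta = \{t_1 \cdots t_k = 0\}$ and the
family is given, in disjoint neighborhoods of the nodes, by
\[
 x_j y_j = t_j, \qquad |x_j|, |y_j| < 2, \qquad 1 \le j \le k .
\]
By a \emph{chart} we mean a relatively compact neighborhood of the origin in
such a deformation, on which $|t_j| < e^{-2}$ for all $j$.
Finitely many charts cover $\mbar_g$.

The class $\kappa$ is that of the Deligne pairing
$\langle \omega, \omega \rangle$ of the relative dualizing sheaf $\omega$,
and it is ample. We fix a smooth metric of positive curvature on
$\langle \omega, \omega \rangle$, and denote its Chern form also by $\kappa$.
We fix a smooth metric $|\cdot|_{\log}$ on $T\mbar_g(-\log \delta)$.
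In a chart, $|v|^2_{\log}$ is comparable to
\[
 \sum_{j \le k} |dt_j(v)/t_j|^2 + \sum_{j > k} |dt_j(v)|^2 .
\]
Finally, we fix a smooth metric $|\cdot|$ on $\omega$, with Chern form $\psi$.
It gives each smooth fiber the area form
$dA := \ip\, \sigma \wedge \bar\sigma / |\sigma|^2$, where $\sigma$ is any
local frame of $\omega$.

\begin{theorem}[\cite{De}, \cite{Mo2}] \label{t:deligne}
There is a bounded smooth function $\Xi$ on $\M_g$ such that
$\pi_* \psi^2 = \kappa + dd^c \Xi$.
\end{theorem}

Here $\pi_*$ is integration over the fibers. Indeed, $\pi_*\psi^2$ is the
Chern form of Deligne's metric on $\langle \omega, \omega \rangle$, and this
metric is continuous on $\mbar_g$.

\subsection{Characteristic functions}
Let $B(r) := \{ b \in B : |p(b)| < r \}$. For a locally finite signed measure
$\Theta$ and a function $u$ on $B$, put
\[
 T(r, \Theta) := \int_1^r \Theta(B(t)) \frac{dt}{t}, \qquad
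 \langle u \rangle_r := \int_0^{2\pi} \sum_{p(b) = re^{i\vartheta}} u(b)
 \frac{d\vartheta}{2\pi} .
\]
For a line bundle $A$ on $\mbar_g$ with a smooth metric, let
$T_A(r) := T(r, f^*c_1(A))$. For a function $k$ on $B$ with closed discrete
support, let $N_k(r) := T(r, \sum_b k(b) [b])$. The function $N_{\ram}$
corresponds to $k(b) = \ord_b dp$.

Jensen's formula states that
\begin{equation} \label{e:jensen}
 2\, T(r, dd^c u) = \langle u \rangle_r - \langle u \rangle_1
\end{equation}
if $u$ is locally a difference of subharmonic functions. So $T_A$ is
independent of the metric up to $O(1)$. If $\sigma_D$ is the canonical section
of an effective divisor $D$ not containing $f(B)$, we get the first main
theorem
\begin{equation} \label{e:fmt}
 T_D(r) = T(r, [f^*D]) + \tfrac12 \langle \log \|\sigma_D \circ f\|^{-2}
 \rangle_r + O(1) \ \ge\ T(r, [f^*D]) - O(1).
\end{equation}
Since $\kappa$ is a positive form and $f$ is not constant, we have
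$T_A = O(T_\kappa)$ and $\log r = O(T_\kappa(r))$.

\begin{lemma} \label{l:jensen}
Let $\Sigma \subset B$ be closed and discrete, and $k$ a function supported on
$\Sigma$. Let $u$ be a smooth function and $\Theta$ a smooth real $(1,1)$-form
on $B \setminus \Sigma$, with $dd^c u \ge \Theta$. Assume that $\Theta$ is
bounded below by a smooth form on $B$, and that
$u \le k(b) \log|s|^{-2} + O(1)$ in a coordinate $s$ centered at each
$b \in \Sigma$. Then $\Theta$ is locally integrable on $B$, and
\[
 T(r, \Theta) \le N_k(r) + \tfrac12 \langle u \rangle_r + O(1).
\]
\end{lemma}

\begin{proof}
Near $b$ the function $u + k(b) \log|s|^2 + C|s|^2$ is bounded above, and
subharmonic for $s \ne 0$. It therefore extends to a subharmonic function.
Hence $dd^c u \ge \Theta - \sum k(b)[b]$ as measures on $B$, and
\eqref{e:jensen} applies.
\end{proof}

\subsection{Higgs bundles}
A Higgs bundle on a complex manifold is a holomorphic vector bundle $V$ with a
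holomorphic $\operatorname{End}(V)$-valued $1$-form $\theta$ such that
$\theta \wedge \theta = 0$. On a compact curve it is \emph{stable} if every
non-zero proper $\theta$-invariant subbundle has smaller slope than $V$.

For a Hermitian metric $h$ on $V$, let $\partial_h + \dbar$ be the Chern
connection, $F$ its curvature, $F^\perp$ the trace-free part of $F$, and
$\theta^*$ the adjoint of $\theta$. Put
\begin{itemize}
 \item $G(h) := F^\perp + [\theta, \theta^*]$, where
   $[\theta, \theta^*] = \theta \wedge \theta^* + \theta^* \wedge \theta$;
 \item $a(h) := \ip \tr(\theta \wedge \theta^*)$, a non-negative
   $(1,1)$-form;
 \item $\Delta(h) := \frac{1}{8\pi^2} \tr (F^\perp \wedge F^\perp)
   = c_2(h) - \frac{e-1}{2e}\, c_1(h)^2$, where $e$ is the rank of $V$.
\end{itemize}

\begin{theorem}[\cite{Hi}, \cite{Si}] \label{t:hs}
A stable Higgs bundle on a compact Riemann surface has a unique metric $H$
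which satisfies $G(H) = 0$ and induces a prescribed smooth metric on $\det V$.
\end{theorem}

We also need the Bott--Chern formula in rank two.

\begin{proposition}[\cite{BC}, \cite{Do}] \label{p:bc}
Let $0 \to E' \to E \to E'' \to 0$ be an extension of holomorphic line bundles.
Give $E'$ and $E''$ the metrics induced by a metric $h$ on $E$. Then
\[
 c_1(h) = c_1(E') + c_1(E''), \qquad
 c_2(h) = c_1(E') \wedge c_1(E'') + dd^c \beta(h).
\]
Here $\beta(h) \ge 0$ is defined as follows. Let $e'$, $e''$ be local
holomorphic frames of $E'$, $E''$, and $\tilde e$ the lift of $e''$ orthogonal
to $E'$. If $\dbar \tilde e = \bar\sigma \otimes e'$, then
$\beta(h) = \ip\, |e'|^2 |e''|^{-2}\, \sigma \wedge \bar\sigma$.
\end{proposition}


\section{The Bogomolov--Miyaoka--Yau inequality for families of curves}

We first reduce Theorem~\ref{t:main} to the existence of a function $U$ on the
tangent bundle of $B$, which one may think of as a multiple of the logarithm
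of a metric. We then construct $U$ and estimate it.

\subsection{Reduction to a local statement} \label{s:2.1}

\begin{theorem} \label{t:local}
Let $B$ be any connected Riemann surface, and $f: B \to \mbar_g$ a
non-constant holomorphic map whose image is not contained in $\delta$.
There are a closed discrete set $\Sigma \subset B$ containing $f^{-1}(\delta)$
and the critical points of $f$, a number $\nu \in [0, n]$, and a smooth real
function $U$ on the non-zero tangent vectors of
$B^\circ := B \setminus \Sigma$, with the following properties.
\begin{enumerate}[\upshape (a)]
 \item $U(cv) = U(v) + \nu \log|c|^2$ for $c \in \cc^*$.
 \item $dd^c\, U(\partial_s) \ge f^*\kappa$ for every local coordinate $s$ on
   $B^\circ$.
 \item $U(v) \le \nu \log |f_* v|^2_{\log} + C$.
 \item $U(\partial_s) \le w(b) \log|s|^{-2} + O(1)$ for a coordinate $s$
   centered at $b \in \Sigma$.
\end{enumerate}
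\end{theorem}

\begin{lemma}
Theorem~\ref{t:local} implies Theorem~\ref{t:main}.
\end{lemma}

\begin{proof}
Away from $\Sigma$ and the ramification points, $p$ is a local coordinate. Put
$u := U(\partial_p)$ and $f' := f_* \partial_p$. Then $dd^c u \ge f^*\kappa$
by (b). Near each excluded point $b$, (a) and (d) give
\[
 u \le \big( w(b) + \nu \ord_b dp \big) \log|s|^{-2} + O(1).
\]
By Lemma~\ref{l:jensen} and (c),
\[
 T_\kappa(r) \le N_w(r) + \nu N_{\ram}(r)
 + \frac{\nu}{2} \langle \log^+ |f'|^2_{\log} \rangle_r + O(1).
\]
The third term is $O(\log T_\kappa(r))$ outside a set of finite measure, by
Lemma~\ref{l:lld}. As $\nu \le n$ and $N_{\ram} \ge 0$, the first inequality
follows. For \eqref{e:parshin}, use
$w(b) \le 3 \sum_q m_q = 3 \ord_b f^*\delta$ and \eqref{e:fmt}.
\end{proof}

\begin{remark} \label{r:compact}
Suppose that $B$ is compact. By (a), the currents $dd^c\, U(\partial_s)$ glue
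to a current of degree $\nu \deg K_B$. As in Lemma~\ref{l:jensen}, it is at
least $f^*\kappa - \sum w(b)[b]$. This proves Proposition~\ref{p:compact}.
\end{remark}

\subsection{Positivity along the fibers} \label{s:2.2}
We begin by choosing $\Sigma$. On a smooth fiber $X_b$ there is an extension
\[
 0 \to \so_{X_b}\, ds \to \Omega_X|_{X_b} \to \omega_{X_b} \to 0 .
\]
So $\Omega_X|_{X_b}$ has degree $n$, and its line subbundles have degree at
most $n$.

\begin{lemma} \label{l:hn}
There is a closed discrete set $\Sigma \subset B$, containing $f^{-1}(\delta)$
and the critical points of $f$, such that one of the following holds over
$B^\circ = B \setminus \Sigma$.
\begin{enumerate}[\upshape (1)]
 \item For every $b$, all line subbundles of $\Omega_X|_{X_b}$ have degree
   less than $2n/3$.
 \item $\Omega_X$ has a holomorphic line subbundle $L$ whose degree $d$ on the
   fibers satisfies $2n/3 \le d \le n$.
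\end{enumerate}
\end{lemma}

\begin{proof}
To a non-zero tangent vector $v$ of $\M_g$ attach the quotient of
$\Omega_{\cbar_g}$, restricted to the corresponding fiber, by the pullbacks of
the covectors annihilating $v$. This is an algebraic family of rank two
bundles, parametrized by the stack $\pp(T\M_g)$ of tangent lines. Where $f$ is
an immersion into $\M_g$, it pulls back to $\Omega_X$.

The derivative of $f$ defines a holomorphic map $B \to \pp(T\mbar_g)$. The
Zariski closure $Y$ of its image is irreducible. Over a dense open substack
$Y^\circ \subset Y \cap \pp(T\M_g)$, the Harder--Narasimhan filtrations of our
bundles form a filtration of the family by subbundles
\cite[Theorem 2.3.2]{HL}. The preimage of $Y \setminus Y^\circ$ is a proper
analytic subset of $B$. Let $\Sigma$ be its union with the critical points.
We are in case (2) if the filtration has a line subbundle of degree at least
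$2n/3$, and in case (1) otherwise.
\end{proof}

In the rest of this subsection and in the next one, we work over $B^\circ$.

Let $V$ be a holomorphic vector bundle on $X$. Consider a rule which assigns a
real $(2,2)$-form $Q(h)$ to each smooth metric $h$ on $V|_{\pi^{-1}(O)}$, for
$O \subset B^\circ$ open. We say that $Q$ is \emph{of positive type} if
\begin{equation} \label{e:type}
 \pi_* Q(h) = P + dd^c M(h),
\end{equation}
where $P \ge 0$ is a smooth $(1,1)$-form independent of $h$, and $M(h) \ge 0$
is a smooth function whose value at $b$ depends only on the metric induced by
$h$ on $V|_{X_b}$.

A combination of such rules with non-negative coefficients is again of
positive type. If $\beta(h)$ is a $(1,1)$-form whose restriction to each fiber
is non-negative and depends only on the metric over that fiber, then
$dd^c\beta(h)$ is of positive type, with $P = 0$.

\begin{proposition} \label{p:higgs}
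Let $(V, \theta)$ be a Higgs bundle on $X$ whose restriction to every fiber is
stable. Then $\Delta(h) + dd^c a(h)$ is of positive type.
\end{proposition}

\begin{proof}
We start with the identity behind Simpson's inequality \cite{Si}. Let
$\eta := \partial_h \theta$. We have $\partial_h \theta^* = 0$,
$\dbar \theta^* = \eta^*$ and
$\dbar\eta = F \wedge \theta - \theta \wedge F$, so
\[
 \dbar\partial \tr(\theta \wedge \theta^*)
 = \dbar \tr(\eta \wedge \theta^*)
 = \tr(F^\perp \wedge [\theta, \theta^*]) + \tr(\eta \wedge \eta^*).
\]
Since $\theta \wedge \theta = 0$, the cyclicity of the trace gives
$\tr([\theta, \theta^*] \wedge [\theta, \theta^*]) = 0$. Hence
\begin{equation} \label{e:simpson}
 \Delta(h) + dd^c a(h) = \frac{1}{8\pi^2}
 \Big( \tr\big(G(h) \wedge G(h)\big) + 2 \tr(\eta \wedge \eta^*) \Big).
\end{equation}

Next, let $\zeta$ be an endomorphism which is self-adjoint for a metric $h_0$,
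and let $h_\tau := h_0(e^{\tau\zeta}\, \cdot\,, \cdot)$. Along this path
$\dot F = \dbar \partial_{h_\tau} \zeta$ and
$\dot\theta^* = [\theta^*, \zeta]$. By the Bianchi identity,
\begin{equation} \label{e:var1}
 \frac{d}{d\tau} \big( \Delta(h_\tau) + dd^c a(h_\tau) \big)
 = dd^c \Big( \ip \tr\big(\zeta\, G(h_\tau)\big) \Big).
\end{equation}
Put $m_b(\tau) := \int_{X_b} \ip \tr(\zeta\, G(h_\tau))$. Integration by parts
on $X_b$ gives
\begin{equation} \label{e:var2}
 m_b'(\tau) = \| \partial_{h_\tau} \zeta^\perp \|^2
 + \| [\zeta, \theta] \|^2 \ \ge\ 0,
\end{equation}
where $\zeta^\perp$ is the trace-free part, and
$\|\sigma\|^2 = \int_{X_b} \ip \tr(\sigma \wedge \sigma^*)$ for an
$\operatorname{End}(V)$-valued $(1,0)$-form $\sigma$.

Fix a smooth metric on $\det V$. By Theorem~\ref{t:hs}, it is induced by a
unique metric $H$ on $V$ which solves $G(H) = 0$ on every fiber. This metric
is smooth on $X$ by the implicit function theorem. Indeed, the linearized
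equation on trace-free self-adjoint endomorphisms over $X_b$ is elliptic and
self-adjoint. By \eqref{e:var2}, its kernel consists of trace-free holomorphic
endomorphisms commuting with $\theta$, and these vanish by stability.

Take local coordinates $(z, s)$ on $X$, with $s$ a coordinate on $B$. The form
$G(H)$ has no $dz \wedge d\bar z$ component. If $\Gamma$ is its coefficient of
$dz \wedge d\bar s$, then $\Gamma^*$ is its coefficient of
$ds \wedge d\bar z$, and
\[
 \tr\big(G(H) \wedge G(H)\big)
 = 2 \tr(\Gamma\Gamma^*)\, (i\, dz \wedge d\bar z) \wedge
   (i\, ds \wedge d\bar s) \ \ge\ 0 .
\]
Also $\tr(\eta \wedge \eta^*) \ge 0$, because $\eta$ has type $(2,0)$. By
\eqref{e:simpson}, the form $P := \pi_*(\Delta(H) + dd^c a(H))$ is
non-negative.

Given $h$, take $h_0 = H$ and choose $\zeta$ so that $h_1 = h$. By
\eqref{e:var1}, equation \eqref{e:type} holds with Donaldson's functional
$M(h)(b) := \int_0^1 m_b(\tau)\, d\tau$. It depends only on the metric over
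$X_b$. It is non-negative by \eqref{e:var2}, since $m_b(0) = 0$.
\end{proof}

The next lemma is the local form of the Hodge index theorem.

\begin{lemma} \label{l:hodge}
If a line bundle $N$ on $X$ has degree zero on the fibers, then $-c_1(N,h)^2$
is of positive type.
\end{lemma}

\begin{proof}
Solving the Poisson equation on the fibers, we find a smooth metric $H$ which
is flat on each of them. As $c_1(N,H)$ has no $dz \wedge d\bar z$ component,
$-c_1(N,H)^2 \ge 0$. For $h = e^{-\phi} H$,
\[
 -\pi_* c_1(N,h)^2
 = -\pi_* c_1(N,H)^2 + dd^c \int_{X_b} d\phi \wedge d^c\phi . \qedhere
\]
\end{proof}

For a subbundle $W \subset \Omega_X$, make $V := W \oplus \so_X$ into a Higgs
bundle by setting
\[
 \theta(\sigma, c) := (0,1) \otimes \sigma .
\]
A metric on $W$ and the trivial metric on $\so_X$ give a metric on $V$. The
corresponding form $a$ is
\[
 a_W = \ip \sum_j \sigma_j \wedge \bar\sigma_j ,
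\]
where $(\sigma_j)$ is an orthonormal frame of $W$. We write $a_\Omega$ when
$W = \Omega_X$. If $L \subset \Omega_X$ has the induced metric, then
$a_L \le a_\Omega$.

\begin{proposition} \label{p:key}
There is a constant $\alpha \in [\frac13, \frac12]$ such that the rule
\[
 Q(h) := c_2(h) - \alpha\, c_1(h)^2 + 2\, dd^c a_\Omega ,
\]
for metrics $h$ on $\Omega_X$, is of positive type.
\end{proposition}

\begin{proof}
Let $W$ have positive degree on the fibers, and let $V'$ be a
$\theta$-invariant subbundle of $V|_{X_b}$. If $\theta$ vanishes on $V'$, then
$V'$ is contained in the trivial bundle $\so\, ds \oplus \so$, and does not
destabilize. Otherwise $V'$ contains the summand $\so$, so
$V' = W' \oplus \so$ for a non-zero subbundle $W'$ of $W|_{X_b}$. It follows
that $V$ is stable on the fibers if $W$ is a line bundle, and also if
$W = \Omega_X$ and we are in case (1) of Lemma~\ref{l:hn}.

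In case (1), take $\alpha = \frac13$. The bundle $\Omega_X \oplus \so_X$ has
$\Delta = c_2(h) - \frac13 c_1(h)^2$, so
$Q(h) = (\Delta + dd^c a_\Omega) + dd^c a_\Omega$. This is of positive type by
Proposition~\ref{p:higgs}.

In case (2), take $\alpha = d/2n$, and put $k := 4 - 1/\alpha \in [1,2]$. The
line bundle $N := L^{n} \otimes (\det \Omega_X)^{-d}$ has degree zero on the
fibers. Give $L$ and $N$ the metrics induced by $h$. Apply
Proposition~\ref{p:bc} to $L \subset \Omega_X$, and use the identity
\[
 x(y - x) - \alpha y^2 = -\frac{1}{4\alpha}(x - 2\alpha y)^2 - \frac{k}{4}x^2
\]
with $x = c_1(L)$ and $y = c_1(h)$. We obtain
\[
 Q(h) = -\frac{c_1(N)^2}{4\alpha n^2}
 + k \Big( -\frac14 c_1(L)^2 + dd^c a_L \Big)
 + dd^c \big( \beta(h) + 2a_\Omega - k a_L \big).
\]
The first term is of positive type by Lemma~\ref{l:hodge}. So is the second,
by Proposition~\ref{p:higgs} for $L \oplus \so_X$, which has
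$\Delta = -\frac14 c_1(L)^2$. So is the third, because
$\beta(h) + 2a_\Omega - k a_L \ge 0$.
\end{proof}

\subsection{Construction of $U$} \label{s:2.3}
Let $v$ be a tangent vector of $\M_g$, and $Z$ the corresponding fiber of the
universal curve. A \emph{lift} of $v$ is a smooth section $\xi$ of the
holomorphic tangent bundle of $\cbar_g$ along $Z$ which projects to $v$. Then
$\dbar\xi$ is a Beltrami differential on $Z$, so $|\dbar\xi|$ is a function.
For a smooth real function $\phi$ on $Z$, define the \emph{energy}
\begin{equation} \label{e:energy}
 \E(\phi, \xi) := \int_Z \Big( d\phi \wedge d^c\phi - \phi\, \psi
 + \big( 2e^{\phi} + e^{2\phi} |\dbar\xi|^2 \big)\, dA \Big).
\end{equation}
If $v$ is a tangent vector of $B^\circ$, its lifts to $X$ correspond to the
lifts of $f_*v$, with the same Beltrami differentials. We use the same
notation for their energy.

\begin{proposition} \label{p:U}
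Let $\nu := n(1/\alpha - 2) \in [0,n]$. There is a smooth function $U$
satisfying {\upshape (a)} and {\upshape (b)} of Theorem~\ref{t:local}, such
that
\begin{equation} \label{e:upper}
 U(v) \le 3 \max\{ \E(\phi, \xi), 0 \} + C
\end{equation}
for every $v \ne 0$, every lift $\xi$ of $f_*v$, and every $\phi$.
\end{proposition}

\begin{proof}
Let $O \subset B^\circ$ be a disk with coordinate $s$. Choose a smooth
function $\gamma > 0$ on $O$, a smooth real function $\phi$ on $\pi^{-1}(O)$,
and a smooth lift $\xi = \partial_s + \xi^z \partial_z$ of $\partial_s$ to
$\pi^{-1}(O)$. The annihilator $\xi^\perp \subset \Omega_X$ is a smooth
complement of $\so\, ds$, and is identified with $\omega$. Let $h$ be the
metric on $\Omega_X$ for which these summands are orthogonal,
$|ds|_h^2 = e^{\phi}/\gamma$, and the metric on $\xi^\perp$ is
$e^{-\phi} |\cdot|^2$.

The subbundle $\so\, ds$ and the quotient $\omega$ have Chern forms
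$dd^c \log\gamma - dd^c\phi$ and $\psi + dd^c\phi$. The orthogonal lift of
$dz$ is $dz - \xi^z ds$. So on each fiber
\[
 a_\Omega = e^\phi\, dA, \qquad
 \beta(h) = \gamma^{-1} e^{2\phi} |\dbar\xi|^2\, dA .
\]
Proposition~\ref{p:bc} and integration by parts on the fibers now give
\begin{align*}
 \pi_* \big( c_2(h) + 2\, dd^c a_\Omega \big)
   &= n\, dd^c \log\gamma + dd^c \E(\phi, \gamma^{-1/2}\xi), \\
 \pi_*\, c_1(h)^2 &= \pi_*\psi^2 + 2n\, dd^c \log\gamma .
\end{align*}
Let $P$ and $M(h)$ be given by Proposition~\ref{p:key}, and define
\begin{equation} \label{e:U}
 U(\partial_s) := \nu \log\gamma
 + \frac{1}{\alpha} \Big( \E(\phi, \gamma^{-1/2}\xi) - M(h) \Big)
 - \Xi \circ f .
\end{equation}
By \eqref{e:type} and Theorem~\ref{t:deligne},
\begin{equation} \label{e:ddcU}
 dd^c\, U(\partial_s) = f^*\kappa + P/\alpha \ \ge\ f^*\kappa .
\end{equation}

We claim that \eqref{e:U} does not depend on $(\gamma, \phi, \xi)$. Let two
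triples give the functions $U_1$ and $U_2$. Using a cutoff function on $O$,
form a third triple which agrees with the first on one non-empty open subset
of $O$, and with the second on another. By \eqref{e:ddcU}, $U_3 - U_1$ and
$U_3 - U_2$ are harmonic. Each vanishes on an open set, because the value of
\eqref{e:U} at $b$ depends only on the data over $b$. Hence $U_1 = U_3 = U_2$.

In another coordinate $s'$, the same metric $h$ is given by the triple
$(|c|^2\gamma, \phi, c\,\xi)$, where $c = ds/ds'$. Therefore
$U(\partial_{s'}) = U(\partial_s) + \nu \log|c|^2$. This shows that $U$ is a
well-defined function of the tangent vector, and that (a) and (b) hold.

Finally, given $v$ at $b$, choose $s$ with $\partial_s = v$ at $b$, and take
$\gamma = 1$. Any pair $(\phi, \xi)$ on $X_b$ extends smoothly to nearby
fibers. Since $M(h) \ge 0$, $1/\alpha \le 3$ and $\Xi$ is bounded,
\eqref{e:upper} follows from \eqref{e:U}.
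\end{proof}

\subsection{Calculation near the nodes} \label{s:2.4}

\begin{proposition} \label{p:neck}
For each chart there is a constant $C$ with the following property. Let $v$ be
a tangent vector at a point of the chart outside $\delta$, such that
$|dt_j(v)| \le 1$ for all $j$. For $1 \le j \le k$ put
\[
 R_j := \log|t_j|^{-2}, \qquad S_j := \log^+ |dt_j(v)/t_j|^2 .
\]
Then there are a lift $\xi$ of $v$ and a smooth function $\phi$ such that
\[
 \E(\phi, \xi) \le C + \sum_{j=1}^k \frac{S_j^2}{R_j} .
\]
\end{proposition}

\begin{proof}
Remove the sets $\{|x_j|, |y_j| \le \frac12\}$ from the versal family. What
remains is submersive over the base. By a partition of unity, the fields
$\partial_{t_l}$ have smooth lifts to it which annihilate $x_j$ near
$\{|x_j| = 1\}$ and $y_j$ near $\{|y_j| = 1\}$. Outside the annuli
$A_j := \{|x_j|, |y_j| \le 1\}$, let $\xi$ be the combination of these lifts
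with coefficients $dt_l(v)$, and let $\phi = 0$. By compactness, this part of
the fiber contributes at most $C$ to the energy.

Now consider one annulus $A$, and drop the index $j$. We have $R > 4$ and
$0 \le S \le R$. On $A$ put
\[
 \tau := \log|x|^{-2} \in [0, R], \qquad
 \rho := \min\{\tau, R - \tau\}, \qquad
 dA_0 := \ip\, \frac{dx \wedge d\bar x}{|x|^2} .
\]
The measure $dA_0$ is the product of $d\tau$ and the angular measure of mass
one. Since $dx/x$ generates $\omega$ near the node, and $\psi$ is smooth on
$\cbar_g$, we have on $A$
\[
 dA \le C\, dA_0, \qquad
 |\psi| \le C (|x|^2 + |y|^2)\, dA_0 \le C e^{-\rho}\, dA_0 .
\]

Let $\xi_x$ and $\xi_y$ be the lifts of $v$ along $A$ which annihilate $x$ and
$y$ respectively. They are holomorphic, and their difference is the vertical
field
\[
 \xi_y - \xi_x = \frac{dt(v)}{t}\, x\partial_x .
\]
Fix a smooth function $\chi$ on the real line, equal to $0$ on $(-\infty,-1]$
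and to $1$ on $[1, \infty)$. On $A$ define
\[
 \xi := \xi_x + \chi\Big(\tau - \frac{R}{2}\Big)(\xi_y - \xi_x), \qquad
 \phi := -\max\Big\{ \frac{S\rho}{R},\ 2\log(1 + \rho) \Big\}.
\]
Together with the choices outside the annuli, this gives a smooth lift $\xi$
and a Lipschitz function $\phi$ on the fiber. We bound the four terms of
\eqref{e:energy} on $A$.
\begin{itemize}
 \item
   $\int_A d\phi \wedge d^c\phi = \int_0^R (d\phi/d\tau)^2\, d\tau
   \le S^2/R + 2\int_0^\infty 4(1+\rho)^{-2}\, d\rho = S^2/R + 8$.
 \item
   $|\phi| \le 2\rho$, so
   $\int_A |\phi\,\psi| \le C \int_0^\infty \rho e^{-\rho}\, d\rho \le C$.
 \item
   $e^\phi \le (1+\rho)^{-2}$, so $\int_A e^\phi\, dA \le C$.
 \item
   $\dbar\xi$ is supported where $\rho \ge R/2 - 1$, a set of $dA_0$-measure
   $2$. There $|\dbar\xi|^2 \le C e^{S}$ and
   $e^{2\phi} \le e^{2-S}$. So $\int_A e^{2\phi} |\dbar\xi|^2\, dA \le C$.
\end{itemize}
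It remains to approximate $\phi$ by smooth functions, uniformly and in the
Dirichlet norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Take $\Sigma$ from Lemma~\ref{l:hn}, and $\nu$, $U$ from
Proposition~\ref{p:U}. We have to check (c) and (d).

Cover $\mbar_g$ by finitely many charts. There is an $\epsilon > 0$ such that
every vector of norm $|\cdot|_{\log} = \epsilon$ satisfies the hypothesis of
Proposition~\ref{p:neck} in each of these charts, with all $S_j = 0$. By
\eqref{e:upper}, $U(v) \le C$ whenever $|f_*v|_{\log} = \epsilon$. Now (c)
follows from (a).

Let $b \in \Sigma$, and take a chart centered at $X_b$. If $m_1, \ldots, m_k$
are the thicknesses of the nodes, then $t_j \circ f$ is $s^{m_j}$ times a unit
for $j \le k$. Hence $|f_*\partial_s|_{\log} = O(1/|s|)$, and (c) gives
\[
 U(\partial_s) \le n \log|s|^{-2} + O(1).
\]
On the other hand, for a small constant $c > 0$, Proposition~\ref{p:neck}
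applies to the vectors $f_*(c\,\partial_s)$ near $b$, with
\[
 R_j = m_j \log|s|^{-2} + O(1), \qquad S_j = \log|s|^{-2} + O(1).
\]
By \eqref{e:upper} and (a),
\[
 U(\partial_s) \le \sum_{j=1}^k \frac{3}{m_j} \log|s|^{-2} + O(1).
\]
The two bounds together give (d).
\end{proof}

This completes the proof of Theorem~\ref{t:main}.

\begin{remark} \label{r:sharp}
The Cartwright--Steger surface is a smooth ball quotient with $c_1^2 = 9$ and
$c_2 = 3$. Its Albanese map is a fibration of genus $19$ over an elliptic
curve \cite{CKY}, and all its fibers are stable \cite{KY}. Thus $\kappa$ has
degree $9$, and there are three nodes, each of thickness one. Pull this family
back to the universal cover $B = \cc$. Then $N_{\ram} = 0$, and $T_\kappa(r)$,
$N_w(r)$ and $3T_\delta(r)$ are asymptotic to the same positive multiple of
$r^2$. So both inequalities of Theorem~\ref{t:main} are asymptotic equalities.
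\end{remark}

\subsection{Applications}
Write $\delta = \sum_{j=0}^{\lfloor g/2 \rfloor} \delta_j$ as usual, where
$\delta_0$ corresponds to the non-separating nodes.

\begin{proof}[Proof of Corollary~\ref{c:thick}]
Suppose that all non-separating nodes have $m_q \ge 3$. Then
$3/m_q \le m_q/3$ for these nodes, and $3/m_q \le 3m_q$ for the others. By
Theorem~\ref{t:main} and \eqref{e:fmt}, outside a set of finite measure,
\begin{equation} \label{e:thick}
 T_\kappa \le \frac13 T_{\delta_0} + 3 \sum_{j \ge 1} T_{\delta_j}
 + O(\log T_\kappa).
\end{equation}
Moriwaki \cite{Mo1} proved that
$(8g+4)\lambda - g\delta_0 - \sum_{j \ge 1} 4j(g-j)\delta_j$ is weakly
positive over $\M_g$. This class is a positive multiple of
\[
 A := \kappa - \frac{g-1}{2g+1}\, \delta_0
 - \sum_{j \ge 1} \Big( \frac{12j(g-j)}{2g+1} - 1 \Big) \delta_j .
\]
Weak positivity implies that, for each rational $\epsilon > 0$, the class
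$A + \epsilon\kappa$ is represented by an effective $\qq$-divisor avoiding any
given point of $\M_g$. Hence $T_A + \epsilon T_\kappa \ge -O(1)$, by
\eqref{e:fmt}. For $g \ge 5$ the coefficient of $-\delta_0$ in $A$ is at least
$4/11$, and that of $-\delta_j$ is at least $37/11$. As
$T_{\delta_j} \ge -O(1)$ for all $j$, we get
\[
 \frac{12}{11} \Big( \frac13 T_{\delta_0} + 3 \sum_{j \ge 1} T_{\delta_j}
 \Big) \le (1 + \epsilon) T_\kappa + O(1).
\]
For $\epsilon < 1/11$ this contradicts \eqref{e:thick}, since
$T_\kappa(r) \to \infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:slope}]
We have the identity of classes
\[
 \kappa - 3\delta = \Big(1 - \frac{c}{3}\Big)(\kappa + \delta)
 + 4(c\lambda - \delta).
\]
By \eqref{e:fmt}, $T_\delta$ and $T_D$ are bounded below. So
$T_\kappa - 3T_\delta \ge (1 - c/3) T_\kappa - O(1)$, and we apply
\eqref{e:parshin}.
\end{proof}

\appendix

\section{A lemma on the logarithmic derivative}
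The lemma below is classical for maps to a projective manifold with a simple
normal crossings divisor. Since $\mbar_g$ is an orbifold and $\delta$ crosses
itself, we include a proof. It follows the method of singular metrics of
\cite{GK}.

\begin{lemma} \label{l:lld}
In the setting of Theorem~\ref{t:main}, let $f' = f_*\partial_p$. Outside a
set of finite measure,
\[
 \langle \log^+ |f'|^2_{\log} \rangle_r = O(\log T_\kappa(r)).
\]
\end{lemma}

\begin{proof}
Scale the metric on $\so(\delta)$ so that
$R := \log\|\sigma_\delta\|^{-2} \ge 1$. In a chart, the functions
$R_j = \log|t_j|^{-2}$, $j \le k$, are pluriharmonic outside $\delta$, and
$4 < R_j \le CR$. If $\chi$ is a smooth real function with compact support in
the chart, the Cauchy--Schwarz inequality gives
\[
 dd^c \frac{\chi^2}{R_j} \ \ge\
 \frac{\chi^2}{R_j^3}\, dR_j \wedge d^c R_j - C\kappa .
\]
Choose finitely many small charts, each invariant under the automorphism group
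of its center, and functions $\chi$ such that the sets $\{\chi = 1\}$ cover
$\mbar_g$. Let $\Psi$ be the sum of all the functions $\chi^2/R_j$ and of
their translates by these groups. Then $\Psi$ is a bounded smooth function on
$\M_g$. After multiplying it by a constant, we have outside $f^{-1}(\delta)$
\[
 dd^c (\Psi \circ f) \ge \Theta - C f^*\kappa, \qquad
 \Theta := \Phi\, dd^c|p|^2, \qquad
 \Phi := \frac{|f'|^2_{\log}}{(R \circ f)^3} .
\]
By Lemma~\ref{l:jensen}, $T(r) := T(r, \Theta)$ is at most
$C T_\kappa(r) + O(1)$.

The functions $T(r)$ and $I(r) := rT'(r) = \Theta(B(r))$ are non-decreasing,
and $I'(r) = 2r \langle \Phi \rangle_r$ almost everywhere. The functions
$T'/(T+1)^2$ and $I'/((I+2)\log^2(I+2))$ are integrable on $[1, \infty)$. So
both are at most $1$ outside a set of finite measure, and there
\[
 \langle \Phi \rangle_r \le \big( (T+1)^2 + 2 \big)
 \log^2 \big( r(T+1)^2 + 2 \big) = O(T_\kappa(r)^4),
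\]
because $\log r = O(T_\kappa(r))$. By \eqref{e:fmt}, we also have
$\langle R \circ f \rangle_r \le 2T_\delta(r) + O(1) = O(T_\kappa(r))$. Since
\[
 \log^+ |f'|^2_{\log} \le \log(1 + \Phi) + 3 \log (R \circ f),
\]
the lemma follows from the concavity of the logarithm.
\end{proof}

\end{document}
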